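\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\X}{\mathcal X}
\newcommand{\sS}{\mathcal S}
\newcommand{\B}{\mathsf B}
\newcommand{\TT}{\mathsf T}
\newcommand{\tw}{\mathsf t}
\newcommand{\tors}{\mathsf{tors}\,\Pi}
\newcommand{\Bic}{\mathsf{Bic}\,\Phi}
\newcommand{\dv}{\underline{\dim}\,}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\add}{\mathsf{add}}

\begin{document}
\title{Biclosed sets and torsion classes of preprojective algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

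\begin{abstract}
We study torsion classes of nilpotent modules over the preprojective algebra of an arbitrary finite graph without loops. We show that taking dimension vectors of real bricks is a surjective homomorphism of complete lattices onto Dyer's extended weak order. Under this map real bricks correspond to completely join-irreducible biclosed sets, and real semibricks to canonical join representations. As an application, we classify real bricks and decide when there is a non-zero map between two of them, in terms of the root system alone.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
For a preprojective algebra of Dynkin type, the lattice of torsion classes is the weak order of the Weyl group \cite{M1}. Bricks correspond to join-irreducible elements and semibricks to canonical join representations \cite{IRRT,A,BCZ,DIRRT}. In type $A$, Mizuno \cite{M2} made this dictionary explicit, and extended it to 2-term simple-minded collections, by means of Reading's arc diagrams \cite{R}.

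Outside Dynkin type the Weyl group is too small for such a dictionary, since its weak order is not even a lattice. Dyer \cite{D2} proposed to replace it by the \emph{extended weak order}, the poset of biclosed sets of positive roots, and conjectured that this poset is a complete lattice. The conjecture was proved in affine type by Barkley--Speyer \cite{BS} and in rank three by Barkley--Defant--Hersh--McCammond--McConville--Speyer \cite{B1,B2}. Barkley \cite{Ba} found cyclic arc diagrams for the affine symmetric group. On the algebraic side, Dana--Speyer--Thomas \cite{DST} matched Reading's shards with some of the real bricks, and showed that not all real bricks arise in this way.

The idea that the extended weak order should be visible in the preprojective algebra comes from this circle of work. The aim of this paper is to prove it for every graph, the wild ones included.

\subsection{Main results}
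Let $\Pi$ be the preprojective algebra of a finite graph without loops; multiple edges are allowed. Let $\tors$ be the lattice of torsion classes of finite dimensional nilpotent $\Pi$-modules, $\Phi$ the set of real roots, and $\Bic$ the extended weak order. A brick is \emph{real} if its dimension vector lies in $\Phi$. These are the bricks without self-extensions \cite{DST}. For $\T\in\tors$ put
\[
\B(\T):=\{\dv X\mid X\in\T\text{ is a real brick}\}.
\]

\begin{thm}\label{main1}
\begin{itemize}
\item[(1)] The map $\B$ is a surjective homomorphism of complete lattices
\[
\B:\tors\longrightarrow\Bic .
\]
Moreover $\B(\bigvee\T_\lambda)$ is the closure of $\bigcup\B(\T_\lambda)$.
\item[(2)] We have $\B(\T)=\B(\T')$ if and only if $\T$ and $\T'$ contain the same real bricks.
\item[(3)] The map $\B$ restricts to a poset isomorphism from the torsion classes generated by real bricks onto $\Bic$.
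\end{itemize}
\end{thm}

For a real brick $X$, put $J(X):=\B(\TT(X))$, where $\TT(X)$ is the torsion class generated by $X$.

\begin{thm}\label{main2}
\begin{itemize}
\item[(1)] The map $J$ is a bijection from real bricks to completely join-irreducible elements of $\Bic$.
\item[(2)] For real bricks $X,Y$, we have $\Hom_\Pi(X,Y)=0$ if and only if some biclosed set contains $J(X)$ and $J(Y)\setminus\{\dv Y\}$ but not $\dv Y$.
\item[(3)] The map $J$ induces a bijection from semibricks of real bricks to canonical join representations in $\Bic$. The finite semibricks correspond bijectively to the joins of finitely many completely join-irreducible elements.
\end{itemize}
\end{thm}

In Dynkin type all bricks are real and all biclosed sets are inversion sets, so we recover the results quoted above. In general we obtain a finite procedure which lists the real bricks of a given dimension vector (Theorem \ref{list}), and a counterpart of the double arc diagrams of \cite{M2} (Theorem \ref{double}).

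The main point is surjectivity. Biclosedness is a condition on rank two subsystems only, and a biclosed set need not be cut out by a stability function, even approximately. We therefore build the torsion class from spherical twists. In Section \ref{sec3} we join two nested biclosed sets by a chain along which roots are added one at a time. In Section \ref{sec4} we show that one such step preserves the required vanishing of cohomology.

Section \ref{sec3} follows the strategy of \cite{BS}, which reduces the existence of these chains, and also the lattice property, to finite arrangements of rank three. We supply the rank three statement. Its proof uses that the Cartan matrix is symmetric and integral, and we make no claim for other Coxeter groups.

\section{Preliminaries}
\textbf{Notation.} We work over an algebraically closed field. We denote by $\A$ the category of finite dimensional nilpotent $\Pi$-modules, by $I$ the set of vertices, and by $S_i$ $(i\in I)$ the simple objects of $\A$. Modules are considered up to isomorphism.

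\subsection{Root systems and biclosed sets}
Let $V$ be the real vector space with basis $\alpha_i=\dv S_i$. Put $(\alpha_i,\alpha_i)=2$, and for $i\neq j$ let $-(\alpha_i,\alpha_j)$ be the number of edges between $i$ and $j$. We write $s_\beta v=v-(v,\beta)\beta$ and $s_i=s_{\alpha_i}$, and denote by $W$ the Weyl group. By a \emph{root} we always mean a real root. Put $N(w)=\Phi^+\cap w(-\Phi^+)$. Let $\cone(\alpha,\beta)$ be the set of combinations of $\alpha,\beta$ with positive coefficients.

The roots of a reflection subgroup form a root system of the same kind, whose positive roots are those lying in $\Phi^+$. If the subgroup is generated by the reflections in three linearly independent roots, then its base consists of three linearly independent roots \cite{D1,MP}.

A \emph{line} is the set of roots in a plane spanned by roots. It is a root system of rank two. Let $\delta,\delta'$ be any base of a line and $c=-(\delta,\delta')$. For $c=0$ the corresponding positive roots are $\delta,\delta'$, and for $c=1$ they are $\delta,\delta+\delta',\delta'$. For $c\ge2$ they are, in angular order, $\delta_1,\delta_2,\dots,\delta_2',\delta_1'$, where
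\[
\delta_k=q_k\delta+q_{k-1}\delta',\quad \delta'_k=q_k\delta'+q_{k-1}\delta,\quad q_0=0,\ q_1=1,\ q_{k+1}=cq_k-q_{k-1}.
\]

\begin{defi}
Let $B\subset Y\subset\Phi^+$. We call $B$ \emph{closed in $Y$} if $Y\cap\cone(\alpha,\beta)\subset B$ for all $\alpha,\beta\in B$, and \emph{biclosed in $Y$} if both $B$ and $Y\setminus B$ are closed in $Y$. We omit $Y$ when $Y=\Phi^+$. The poset $\Bic$ consists of the biclosed sets, ordered by inclusion. A \emph{reflection order} is a total order on $\Phi^+$ all of whose initial sections are biclosed.
\end{defi}

Put $\widehat B=B\cup-(Y\setminus B)$. Then $B$ is biclosed in $Y$ if and only if no three roots of $\widehat B$ have a vanishing combination with positive coefficients. For $Y=\Phi^+$ we define $w\cdot B$ by $\widehat{w\cdot B}=w\widehat B$. This action of $W$ on subsets of $\Phi^+$ preserves $\Bic$.

\begin{lemm}\label{flip}
If $\beta\notin A$ and both $A$ and $A'=A\cup\{\beta\}$ are biclosed, then $s_\beta\cdot A=A'$.
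\end{lemm}
\begin{proof}
The sets $\widehat A$ and $\widehat{A'}$ differ only in $\pm\beta$. If $\alpha$ lies in both, then $s_\beta\alpha$ equals $\alpha$ or lies in one of $\cone(\alpha,\pm\beta)$. So $s_\beta\alpha$ lies in one of the two sets, and hence in both.
\end{proof}

\subsection{Torsion classes and semibricks}
A \emph{semibrick} is a set of pairwise Hom-orthogonal bricks. We recall the following facts, valid in any abelian length category \cite{A,AP,BCZ,DIRRT}.
\begin{itemize}
\item[(T1)] An inclusion $\T\subset\T'$ is a cover $\T\lessdot\T'$ if and only if $\T'\cap\T^\perp$ contains exactly one brick $X$, called the \emph{label}. In this case $\T=\T'\cap{}^\perp X$.
\item[(T2)] If $X$ belongs to a semibrick $\sS$, then every non-zero map from an object of $\TT(\sS)$ to $X$ is surjective, and $\TT(\sS)\cap{}^\perp X\lessdot\TT(\sS)$ has label $X$. In particular $\TT(X)_*:=\TT(X)\cap{}^\perp X$ contains every torsion class properly contained in $\TT(X)$.
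\item[(T3)] The labels of the lower covers of a torsion class form a semibrick, and so do those of its upper covers.
\item[(T4)] A torsion class generated by finitely many modules is generated by a finite semibrick (take generators of minimal total length).
\end{itemize}

A \emph{canonical join representation} is a set $C$ of elements of a complete lattice with two properties: no proper subset of $C$ has the same join, and whenever $\bigvee C=\bigvee C'$, each member of $C$ lies below a member of $C'$.

\subsection{Spherical twists}
Let $\D$ be the thick subcategory generated by the $S_i$ in the derived category of the derived preprojective algebra. It is Hom-finite and 2-Calabi--Yau, and has a bounded t-structure with heart $\A$. Each $S_i$ is 2-spherical. The twists $\tw_i$ along the $S_i$ are autoequivalences which satisfy the braid relations and induce $s_i$ on the Grothendieck group \cite{Ke,ST,MY}. We have $\tw_iS_i=S_i[-1]$, and $\tw_i^{\pm1}S_j\in\A$ for $j\ne i$.

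By the Calabi--Yau property, the triangles defining $\tw_iM$ and $\tw_i^{-1}M$ have the same third term:
\begin{equation}\label{tri}
M\to\tw_iM\to P\to M[1],\qquad P\to\tw_i^{-1}M\to M\to P[1],
\end{equation}
where $P=\bigoplus_n\Hom(S_i,M[n])\otimes S_i[1-n]$. This gives the following observation.

\begin{lemm}\label{skein}
Let $\U$ (resp. $\V$) be a subcategory of $\D$ closed under extensions and $[1]$ (resp. $[-1]$).
\begin{itemize}
\item[(1)] If $M,\tw_iM\in\U$, then $\tw_i^{-1}M\in\U$.
\item[(2)] If $M,\tw_i^{-1}M\in\V$, then $\tw_iM\in\V$.
\end{itemize}
\end{lemm}
\begin{proof}
In (1) the first triangle gives $P\in\U$, and then we use the second. The proof of (2) is dual.
\end{proof}

For $\T\in\tors$ put
\[
\U_\T=\{M\in\D^{\le0}\mid H^0M\in\T\},\qquad \V_\T=\U_\T^\perp=\{M\in\D^{\ge0}\mid H^0M\in\T^\perp\}.
\]
By \cite{HRS}, the $\U_\T$ are exactly the aisles between $\D^{\le-1}$ and $\D^{\le0}$. They are also exactly the subcategories between these two which are closed under extensions.

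\section{Chains of biclosed sets}\label{sec3}

\subsection{Rank three}
In this subsection $\Phi$ has rank three. The \emph{chambers} are the $W$-translates of $C_0=\{x\in V^*\mid x(\alpha_i)>0\ \forall i\}$. Let $U$ be the interior of the Tits cone, that is, the set of $x\in V^*$ with $x(\beta)\le0$ for only finitely many $\beta\in\Phi^+$.

We use the following standard facts \cite[\S3.12]{K}. The set $U$ is open, convex and $W$-stable. Each $x\in U$ lies in the closure of a chamber $wC_0$, where $\ell(w)$ is the number of positive roots on which $x$ is negative. The roots vanishing at $x$ are then $w\Phi_L$ for a finite standard parabolic subsystem $\Phi_L$.

Since $U$ is open, $x(\beta)\to\infty$ as $\beta$ runs through $\Phi^+$. So the set
\[
\Phi(x,h):=\{\beta\in\Phi\mid |x(\beta)|<h\}
\]
is finite. For a root $\gamma$ put
\[
u_\gamma:=\tfrac12(x+s_\gamma x)=x-\tfrac12x(\gamma)(\gamma,-)\in U.
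\]
It depends on $x$, and $u_\gamma(\gamma)=0$.

\begin{lemm}\label{rk2}
Let $x\in U$ and let $\beta,\gamma$ be linearly independent roots.
\begin{itemize}
\item[(1)] If $x(\beta)=x(\gamma)=0$, then $|(\beta,\gamma)|\le1$. If $x(\beta),x(\gamma)>0$, then $(\beta,\gamma)<\frac{x(\beta)}{x(\gamma)}+\frac{x(\gamma)}{x(\beta)}$.
\item[(2)] If $x(\beta)\ge x(\gamma)>0$, then $u_\gamma(\beta)>0$.
\item[(3)] Assume that $x(\beta)=x(\gamma)=1$ and that $\beta,\gamma$ is not a base of its line. Then $\gamma=a\beta-b\nu$ for a root $\nu$ and integers $1\le a\le b$, so that $x(\nu)=(a-1)/b\in[0,1)$. Moreover $c:=(\beta,\nu)\geq1$ and $a^2+b^2-cab=1$. If $a=1$, then $b=c$. If $a\ge2$, then $c\ge2$, and either $a>c$ or $(a,b)=(c,c^2-1)$.
\end{itemize}
\end{lemm}
\begin{proof}
(1) The first claim holds because only finitely many roots vanish at $x$. For the second, take a base $\delta,\delta'$ of the line on which $x\ge0$. The vector $z=x(\gamma)\beta-x(\beta)\gamma$ is killed by $x$, so $z=r\delta-s\delta'$ with $rs\ge0$. Hence $(z,z)>0$, which is the claim.

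(2) This follows from (1).

(3) Choose a base $\beta,-\nu$ of the line for which $\gamma$ is positive. Then $\gamma=a\beta-b\nu$ with $a,b\ge1$, and $(\gamma,\gamma)=2$ gives the quadratic relation. We have $a(\beta,\gamma)=1+a^2-b^2$, and $(\beta,\gamma)\le1$ by (1). Hence $a\le b$. The rest is read off from the list of roots of a line.
\end{proof}

A \emph{region} of a finite set $Y=-Y$ of roots is a connected component of $V^*\setminus\bigcup_{\beta\in Y}\beta^\perp$. Assume that $Y$ spans $V$. The \emph{walls} of a region $R$ are the roots in $Y$ spanning the extreme rays of the cone $K_R=\{v\in V\mid v\ge0\text{ on }R\}$. They are cyclically ordered, and $Y\subset K_R\cup-K_R$.

The next lemma says that our arrangements are bineighborly in the sense of \cite{Mc}.

\begin{lemm}\label{tight}
Assume that $x\in U$ vanishes on no root and that $Y=\Phi(x,h)$ spans $V$. Let $R$ be a region of $Y$.
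\begin{itemize}
\item[(1)] Two adjacent walls of $R$ on which $x$ has the same sign form a base of their line.
\item[(2)] If $x$ has the same sign on three consecutive walls, then $R$ has only three walls.
\end{itemize}
\end{lemm}
\begin{proof}
Replacing $R$ by $-R$, we may assume that the sign is positive.

(1) Let $\xi,\xi'$ be the walls, and $\delta,\delta'$ the base of their line on which $x>0$. Since $\xi,\xi'$ are independent non-negative integral combinations of $\delta,\delta'$, we have $\delta,\delta'\in Y$. So $\delta,\delta'$ lie in the face of $K_R$ spanned by $\xi,\xi'$, and hence coincide with $\xi,\xi'$.

(2) Let $\xi,\sigma,\xi'$ be the walls. After a small change of $x$ and $h$ which preserves $Y$ and the signs of all roots, $u=u_\sigma$ vanishes only on $\pm\sigma$. By (1), $(\xi,\sigma),(\xi',\sigma)\le0$, so $u(\xi),u(\xi')>0$. Thus $u$ is interior to a facet of $R$, and there is a chamber $C\subset R$ with wall $\sigma$ whose closure contains $u$.

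Suppose that $x\notin C$. Then $x(\tau)<0$ for some wall $\tau\ne\sigma$ of $C$. Since $u(-\tau)<0$, Lemma \ref{rk2}(2) gives $0<x(-\tau)<x(\sigma)$. So $\tau\in Y$, and $\tau\in K_R$. The edge $\sigma^\perp\cap\tau^\perp\cap\overline C$ defines a two-dimensional face of $K_R$ containing $\sigma$ and $\tau$. This face is spanned by $\sigma,\xi$ or by $\sigma,\xi'$, which contradicts $x(\tau)<0$.

Thus $x\in C$. As $Y$ spans $V$, each wall of $C$ occurs with a positive integral coefficient in some root of $Y$, and so belongs to $Y$. Hence $R=C$.
\end{proof}

\begin{defi}
Fix roots $\gamma',\rho'$ and put $v=\gamma'+\rho'$. Consider a triple $(x,\gamma,\rho)$ such that $x\in U$, the roots $\gamma,\rho$ form a base of a line, $x(\gamma)=x(\rho)=1$, and $\gamma,\rho,v$ is a basis of $V$. Let $p\in V^*$ be the coefficient of $v$ in this basis. We call the triple an \emph{obstruction} if the following conditions hold.
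\begin{itemize}
\item[(O1)] The functionals $x,p,u_\gamma,u_\rho$ are positive on $\gamma'$ and on $\rho'$.
\item[(O2)] $\Phi(x,1)\ne\emptyset$.
\item[(O3)] If a root $\beta=r\gamma+s\rho+tv$ satisfies $|x(\beta)|<1$, or satisfies $x(\beta)=1$ and $t>0$, then $rs<0$.
\end{itemize}
\end{defi}

\begin{lemm}\label{noobs}
There is no obstruction.
\end{lemm}
\begin{proof}
Let $(x,\gamma,\rho)$ be one, and put $x_t=x+tp$ for $t\ge0$.

\textbf{Step 1.} We move $x$ until a third root takes the value $1$.

Suppose first that no root satisfies $x(\beta)\ge1$ and $p(\beta)<0$. Then $x_t\in U$ and $\Phi(x_t,1)\subset\Phi(x,1)$ for all $t\geq0$. Since $p$ vanishes on no root of $\Phi(x,1)$, we have $\Phi(x_t,1)=\emptyset$ for large $t$. The chamber of $x_t$ then has walls $\gamma,\rho$ and a third root $\alpha$. The roots $\gamma',\rho'$ are positive on it, so
\[
v=v_1\gamma+v_2\rho+v_3\alpha,\qquad v_1,v_2\ge0,\quad v_3>0.
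\]
By (O3), $|x(\alpha)|\ge1$. Since $p(-\alpha)<0$, we get $x(\alpha)\ge1$. Then $\Phi(x,1)=\emptyset$, contrary to (O2).

So we may let $t_1$ be the infimum of $(x(\beta)-1)/|p(\beta)|$ over the roots with $x(\beta)\ge1$ and $p(\beta)<0$. Then
\begin{equation}\label{keep}
x(\beta)\ge1\ \Longrightarrow\ x_{t_1}(\beta)\ge1 .
\end{equation}
Hence $x_{t_1}\in U$, and the infimum is attained because $U$ is open. Condition (O1) holds for $x_{t_1}$. So does (O3): if $t_1>0$, then by \eqref{keep} every root to which it applies lies in $\Phi(x,1)$.

We replace $x$ by $x_{t_1}$. Now there is a root $\sigma$ with $x(\sigma)=1$ and $p(\sigma)<0$. For any such $\sigma$ and any $\xi\in\{\gamma',\rho',v\}$ we have
\begin{equation}\label{exp}
\xi=\lambda(e\gamma+f\rho-\sigma),\qquad \lambda,e,f>0,\quad e+f>1,\quad u_\sigma(\xi)>0.
\end{equation}
Indeed, applying $p,u_\rho,u_\gamma,x,u_\sigma$ in turn gives these five inequalities, by (O1) and Lemma \ref{rk2}(2). Condition (O2) still holds. Otherwise $\gamma,\rho,\sigma$ would be the walls of the chamber of $x$, contradicting \eqref{exp} for the root $\gamma'$.

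From now on $\lambda,e,f$ refer to $\xi=v$.

\textbf{Step 2.} We reduce to the case where neither $\gamma,\sigma$ nor $\rho,\sigma$ is a base of its line.

Assume that $\gamma,\sigma$ is a base; the other case is symmetric. We claim that $(x,\gamma,\sigma)$ is an obstruction. Condition (O1) follows from \eqref{exp}. Suppose that
\[
\beta=r\gamma+s\sigma+tv=(r+se)\gamma+sf\rho+(t-s/\lambda)v
\]
violates the new condition (O3), so that $rs\ge0$. The old condition (O3) gives $x(\beta)=1$, $t>0$ and $p(\beta)\le0$. Thus $s>0$ and $r\ge0$. Moreover $u_\beta(v)>0$, by \eqref{exp} if $p(\beta)<0$, and by (O1) if $p(\beta)=0$, in which case $\beta\in\{\gamma,\rho\}$. Then $u_\beta(\beta)>0$, which is absurd. This proves the claim.

We repeat Steps 1 and 2, and show that the process stops. The image of $\cone(\gamma,\rho)$ in $V/\mathbb Rv$ shrinks strictly each time, so no pair occurs twice. Let $\Psi$ be the set of roots on which the initial $x$ is at least $1$. It contains all but finitely many positive roots. By \eqref{keep} and Lemma \ref{rk2}(2), at every stage $u_\gamma$ and $u_\rho$ are non-negative on $\Psi$. So they lie in the closures of finitely many chambers. Only finitely many roots vanish at some point of $U$ in these closures. Hence only finitely many pairs can occur.

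\textbf{Step 3.} By Lemma \ref{rk2}(3) we can now write
\[
\gamma=a\sigma-b\nu,\qquad \rho=a^*\sigma-b^*\nu^*,\qquad \nu,\nu^*\in\Phi(x,1).
\]
Put $c=(\sigma,\nu)$, $c^*=(\sigma,\nu^*)$ and $g=(\nu,\nu^*)$. We say that a non-zero multiple of $e'\gamma+f'\rho-\sigma$ has \emph{position} $(e',f')$. For a root with this position, the conclusion of (O3) reads
\[
(e'-e)(f'-f)<0 .
\]
The positions of $\nu$ and $\nu^*$ are $(1/a,0)$ and $(0,1/a^*)$. So $e<1/a$ and $f<1/a^*$. Since $e+f>1$, we may assume by symmetry that $a=1$. Then $x(\nu)=0$ and $c\nu=\sigma-\gamma$.

By \eqref{exp} and $e<1$, we have $u_\rho(\sigma)<u_\rho(\gamma)$. This means $u_\rho(\nu)<0$, that is, $(\nu,\rho)>0$. The root $s_\nu\rho$ therefore has $x(s_\nu\rho)=1$, $p(s_\nu\rho)>0$ and position $(1,c/(\nu,\rho))$. By (O3),
\begin{equation}\label{f}
c/(\nu,\rho)<f<1/a^*.
\end{equation}
As $(\nu,\rho)=a^*c-b^*g$, it follows that $g\le-1$.

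\textbf{(Case 1)} Let $a^*=1$. Then $x(\nu^*)=0$, so $g=-1$ by Lemma \ref{rk2}(1), and $(\nu,\rho)=(\nu^*,\gamma)=c+c^*$. By \eqref{f} and its symmetric version,
\[
e>\frac{c^*}{c+c^*},\qquad f>\frac c{c+c^*}.
\]
The two right-hand sides form the position of the root $\nu+\nu^*\in\Phi(x,1)$. This contradicts (O3).

\textbf{(Case 2)} Let $a^*\ge2$, so that $c^*\ge2$ and $n:=x(\nu^*)=(a^*-1)/b^*>0$. By Lemma \ref{rk2}(1) and the quadratic relation,
\[
c^*+1\le c^*-cg=(\gamma,\nu^*)<n+\frac1n=c^*+\frac{c^*}{a^*-1}-\frac2{b^*}.
\]
Hence $a^*\le c^*$. So $(a^*,b^*)=(c^*,c^{*2}-1)$ and $n=1/(c^*+1)$. The inequality now forces $c=-g=1$. Then $x$ vanishes on the linearly independent roots $\nu$ and $s_{\nu^*}\gamma=\gamma-(c^*+1)\nu^*$, whose inner product is $c^*\ge2$. This contradicts Lemma \ref{rk2}(1).
\end{proof}

\begin{lemm}\label{meet}
Assume that $x\in U$ vanishes on no root, that $\gamma,\rho$ are the only roots on which $x=1$, and that they form a base of a line. If a region $R$ of $\Phi(x,1)$ meets $\gamma^\perp$ and $\rho^\perp$, then it meets $\gamma^\perp\cap\rho^\perp$.
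\end{lemm}
\begin{proof}
Suppose not. Then $\Phi(x,1)\neq\emptyset$, and it contains no root of the line of $\gamma,\rho$. So $Y=\Phi(x,1)\cup\{\pm\gamma,\pm\rho\}$ spans $V$, and $\overline R\cap\gamma^\perp\cap\rho^\perp=0$. Hence $R$ contains a region $R_1$ of $Y$ in which $\pm\gamma$ and $\pm\rho$ give non-adjacent walls. We may assume that $\gamma$ is a wall.

The sign of $x$ changes at most twice along the cycle of walls. We have $Y=\Phi(x,h)$ for $h$ slightly larger than $1$, so Lemma \ref{tight} applies. It shows that the walls are $\gamma,\gamma',-\rho,-\rho'$ in cyclic order, with $x(\gamma'),x(\rho')>0$ and $(\gamma,\gamma'),(\rho,\rho')\le0$. The diagonals of this quadrilateral cross, so
\[
k\gamma-l\rho=k'\gamma'-l'\rho',\qquad k,l,k',l'>0 .
\]
Pairing with $\gamma$ and with $\rho$ gives $(\gamma,\rho')<0$ and $(\rho,\gamma')<0$. The relation also shows that $\gamma',\rho'$ lie on the same side of the plane spanned by $\gamma,\rho$. Thus (O1) holds.

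Modulo $v=\gamma'+\rho'$, both $\gamma'$ and $-\rho'$ are positive multiples of $k\gamma-l\rho$. Since $Y\subset K_{R_1}\cup-K_{R_1}$, condition (O3) follows. This contradicts Lemma \ref{noobs}.
\end{proof}

\begin{prop}\label{clean}
Assume that $x\in C_0$ takes distinct values on distinct roots. If $B$ is biclosed in $\Phi^+\cap\Phi(x,h)$, then some $\theta\in V^*$ is positive on $\widehat B$.
\end{prop}
\begin{proof}
We use induction on the size of $\Phi(x,h)$. Let $\gamma$ be its root with the largest value of $x$, and scale $x$ so that $x(\gamma)=1$. By induction $\widehat B$ determines a region $R$ of $\Phi(x,1)$. If $R$ meets $\gamma^\perp$, we are done. Otherwise, replacing $B$ by its complement if necessary, we may assume that $\gamma>0$ on $R$. It suffices to write $\gamma$ as a positive combination of two roots of $\Phi(x,1)$ which are positive on $R$, for then $\gamma\in\widehat B$.

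A small perturbation of $x$ with $x(\gamma)=1$ does not change $\Phi(x,1)$, so we may take $x$ generic. Put $x_t=x+tu_\gamma\in U$ for $t\ge0$. By Lemma \ref{rk2}(2), the sets $\Phi(x_t,1)$ decrease with $t$, and by genericity they become empty. A pair $\pm\rho$ leaves at a time when $x_t(\rho)=1$.

As $x$ varies, the point $x_t$ at this time varies in an open part of $\{y\mid y(\gamma)=y(\rho)=1\}$. No third root is an affine combination of $\gamma,\rho$. If $\gamma,\rho$ is a base of its line, no root is proportional to $\gamma-\rho$. So by genericity the pairs leave one at a time, and Lemma \ref{meet} applies to $x_t$ whenever $\gamma,\rho$ is a base.

There is thus a time $t$, at which $\pm\rho$ leaves, with the following property. The region $R'\supset R$ of $\Phi(x_t,1)$ meets $\gamma^\perp$, but the part of $R'\setminus\rho^\perp$ containing $R$ does not. Then $R'$ meets $\rho^\perp$ but not $\gamma^\perp\cap\rho^\perp$. By Lemma \ref{meet}, $\gamma,\rho$ is not a base. By Lemma \ref{rk2}(3),
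\[
a\gamma=\rho+b\nu,\qquad a,b>0,\quad\nu\in\Phi(x_t,1).
\]
On $R'\cap\rho^\perp$ we have $\gamma>0$, so $\nu>0$ on $R'$. On $R'\cap\gamma^\perp$ we then have $\rho<0$, so $\rho>0$ on $R$. Thus $\rho$ and $\nu$ are the required roots.
\end{proof}

\subsection{Reflection orders}
We return to arbitrary rank. The arguments of this subsection are essentially those of \cite{BS}.

Fix $x\in V^*$ whose values $x(\alpha_i)$ are positive and linearly independent over $\mathbb Q$. List the positive roots as $\gamma_1,\gamma_2,\dots$ by increasing value of $x$. Put $\Phi_n=\{\gamma_1,\dots,\gamma_n\}$ and $\Phi_\infty=\Phi^+$. We say that $A\subset\Phi_{n-1}$ \emph{forces $\gamma_n$ in} (resp. \emph{out}) if $\gamma_n\in\cone(\alpha,\beta)$ for some $\alpha,\beta$ in $A$ (resp. in $\Phi_{n-1}\setminus A$).

\begin{lemm}\label{force}
Let $A$ be biclosed in $\Phi_{n-1}$.
\begin{itemize}
\item[(1)] The set $A$ does not force $\gamma_n$ both in and out.
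\item[(2)] The set $A$ (resp. $A\cup\{\gamma_n\}$) is biclosed in $\Phi_n$ if and only if $A$ does not force $\gamma_n$ in (resp. out).
\end{itemize}
\end{lemm}
\begin{proof}
(1) Suppose it does. If the two pairs lie on one line, then membership in $A$ changes at least twice along this line, which is impossible. Otherwise they lie on two lines through $\gamma_n$. Each line is generated by $\gamma_n$ and one more root, so both lie in a subsystem of rank three. The functional given by Proposition \ref{clean} for this subsystem is then both positive and negative on $\gamma_n$, a contradiction.

(2) Only the ``if'' part needs proof. The remaining possible violation is a triple $\xi\in\cone(\gamma_n,\eta)$ with $\xi,\eta\in\Phi_{n-1}$, where $\gamma_n$ and $\eta$ are in one of the two sets and $\xi$ is in the other. Since $x(\xi)<x(\gamma_n)$, the root $\gamma_n$ is not in the positive base of this line. So $\gamma_n\in\cone(\mu,\xi)$ for a member $\mu\in\Phi_{n-1}$ of that base. As $A$ is biclosed, $\mu$ is in the same set as $\xi$. Thus $\gamma_n$ is forced into that set, contrary to the assumption.
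\end{proof}

\begin{prop}\label{chain}
\begin{itemize}
\item[(1)] Let $B\subset B'$ be biclosed in $\Phi_m$, where $m\le\infty$. Then there is a reflection order in whose restriction to $\Phi_m$ both $B$ and $B'$ are initial sections.
\item[(2)] The closure of a union of biclosed sets is biclosed.
\end{itemize}
\end{prop}
\begin{proof}
(1) Suppose that $\Phi_{n-1}$ has been ordered so that all initial sections are biclosed in $\Phi_{n-1}$, and so that the parts of $B$ and $B'$ in $\Phi_{n-1}$ are initial when $n-1\le m$. Forcing $\gamma_n$ in passes to larger sections, and forcing it out passes to smaller ones.

We claim that a section $A$ which forces $\gamma_n$ out cannot be followed immediately by a section $A\cup\{\beta\}$ which forces it in. Otherwise, by Lemma \ref{force}(1), both forcing pairs contain $\beta$. Write them as $\beta,\nu$ and $\beta,\nu'$, with $\nu\notin A\cup\{\beta\}$ and $\nu'\in A$. Then $\nu'\in\cone(\beta,\nu)$ or $\nu\in\cone(\beta,\nu')$. So $A$ or $A\cup\{\beta\}$ is not biclosed, and the claim follows.

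Let $A_0$ be the larger of the sections cut out by those of $B,B'$ which omit $\gamma_n$. Let $A_1$ be the smaller of the sections cut out by those which contain $\gamma_n$. If there is no such set, or if $n>m$, take $A_0=\emptyset$ and $A_1=\Phi_{n-1}$ respectively. Then $A_0\subset A_1$, the section $A_0$ does not force $\gamma_n$ in, and $A_1$ does not force it out. By the claim, some section between them forces nothing. We insert $\gamma_n$ right after it. By Lemma \ref{force}(2) the induction continues, and in the limit we get the desired order.

(2) Let $A$ be the union. Define $B$ recursively: $\gamma_n\in B$ if and only if $\gamma_n\in A$ or $B\cap\Phi_{n-1}$ forces $\gamma_n$ in. A root $\gamma_n\in A$ is never forced out, since it lies in a biclosed subset of $A$. So $B$ is biclosed by Lemma \ref{force}. It lies between $A$ and the closure of $A$, and hence equals that closure.
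\end{proof}

\section{Biclosed sets and torsion classes}\label{sec4}

\subsection{From torsion classes to biclosed sets}
We first recall reflections of torsion classes (cf. \cite{BKT}). Each $S_i$ lies in $\T$ or in $\T^\perp$. We have $\tw_i^{-1}\D^{\le0}\subset\D^{\le0}$, as one checks on simple modules.

If $S_i\in\T$, then $\tw_i\D^{\le-1}\subset\U_\T$, again by looking at simple modules. So $\tw_i^{-1}\U_\T$ lies between $\D^{\le-1}$ and $\D^{\le0}$, and it does not contain $S_i$. If $S_i\notin\T$, then likewise $\tw_i^{-1}\D^{\ge1}\subset\V_\T$. So $\tw_i\U_\T$ lies between $\D^{\le-1}$ and $\D^{\le0}$, and it contains $S_i$. We may therefore define $s_i\T$ by
\[
\U_{s_i\T}=\begin{cases}\tw_i^{-1}\U_\T&\text{if }S_i\in\T,\\ \tw_i\,\U_\T&\text{if }S_i\notin\T.\end{cases}
\]
This is an involution of $\tors$. It exchanges the intervals $[0,{}^\perp S_i]$ and $[\add S_i,\A]$ by poset isomorphisms.

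\begin{lemm}\label{cover}
Let $\T\lessdot\T'$ have label $X$.
\begin{itemize}
\item[(1)] If $X=S_i$, then $s_i\T=\T'$.
\item[(2)] If $X\ne S_i$, then $s_i\T\lessdot s_i\T'$. Its label is $\tw_i^{-1}X$ if $S_i\in\T$, and $\tw_iX$ otherwise. In both cases it has dimension vector $s_i(\dv X)$.
\end{itemize}
\end{lemm}
\begin{proof}
(1) By (T1), $\U_\T=\U_{\T'}\cap{}^\perp S_i$. Let $M\in\U_\T$. For $n\ge2$ the space $\Hom(S_i,M[n])$ is dual to $\Hom(M,S_i[2-n])=0$. So the object $P$ of \eqref{tri} lies in $\U_{\T'}$, and hence $\tw_i^{\pm1}M\in\U_{\T'}$. Moreover $\Hom(\tw_i^{-1}M,S_i)=\Hom(M,S_i[-1])=0$, so $\tw_i^{-1}M\in\U_\T$. Thus $\T\subset s_i\T\subset\T'$. Since $S_i\in s_i\T$, we get $s_i\T=\T'$.

(2) Both or neither of $\T,\T'$ contain $S_i$. So the same twist is applied to both, and hence to $\T'\cap\T^\perp=\U_{\T'}\cap\V_\T$.
\end{proof}

\begin{prop}\label{count}
\begin{itemize}
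\item[(1)] For $\T\subset\T'$ and $\beta\in\Phi^+$, any maximal chain from $\T$ to $\T'$ has exactly one cover whose label has dimension vector $\beta$ if $\beta\in\B(\T')\setminus\B(\T)$, and none otherwise. Moreover $\B(\A)=\Phi^+$.
\item[(2)] $\B(s_i\T)=s_i\cdot\B(\T)$.
\item[(3)] $\B(\T)$ is biclosed.
\end{itemize}
\end{prop}
\begin{proof}
(1), (2) Call $c:\tors\to\{0,1\}$ a \emph{counter} for $\beta$ if $c(0)=0$, $c(\A)=1$, and every maximal chain from any $\T$ to any $\T'\supset\T$ has exactly $c(\T')-c(\T)$ covers with label of dimension vector $\beta$. A counter is unique if it exists.

The indicator of $S_i\in\T$ is a counter for $\alpha_i$. Indeed, in a maximal chain along which it changes, the union of the members not containing $S_i$ is covered by the intersection of the other members, with label $S_i$.

Let $\beta\ne\alpha_i$ and let $c$ be a counter for $s_i\beta$. We claim that $c'(\T):=c(s_i\T)$ is a counter for $\beta$. The map $s_i$ interchanges the two ends of a cover labelled $S_i$, and $c$ agrees on them because $s_i\beta\ne\alpha_i$. So $c'$ agrees on them too. In particular $c'(0)=0$ and $c'(\A)=1$. Now cut a maximal chain at its cover labelled $S_i$, if there is one, and apply Lemma \ref{cover}(2) to each piece. This proves the claim.

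By induction on height, every $\beta\in\Phi^+$ has a counter $c_\beta$, and $c_\beta(\T)=c_{s_i\beta}(s_i\T)$ whenever $\beta\ne\alpha_i$. If $c_\beta(\T)=1$, then $\T$ contains a brick of dimension vector $\beta$, namely a label in a maximal chain from $0$ to $\T$. Conversely, such a brick $X\in\T$ labels $\TT(X)_*\lessdot\TT(X)\subset\T$, so $c_\beta(\T)=1$. Thus $c_\beta$ is the indicator of $\beta\in\B(\T)$, and (1) and (2) follow.

(3) By (1), a maximal chain from $0$ to $\A$ through $\T$ defines a total order $\prec$ on $\Phi^+$ in which $\B(\T)$ is initial. Let $\T_-\lessdot\T_+$ be the cover belonging to $\beta$. By Lemma \ref{cover}(2), a sequence of simple reflections turns it into a cover labelled by a simple module. So Lemma \ref{cover}(1) and assertion (2) give $\B(\T_+)=s_\beta\cdot\B(\T_-)$. For a positive root $\alpha\ne\beta$ this means:
\begin{itemize}
\item if $s_\beta\alpha\in\Phi^+$, then $\alpha$ and $s_\beta\alpha$ are on the same side of $\beta$ in $\prec$;
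\item otherwise, $\alpha$ and $-s_\beta\alpha$ are on opposite sides of $\beta$.
\end{itemize}
Consider a line with positive base $\delta\prec\delta'$. The first rule gives $\delta\prec s_\delta\delta'$ and $s_{\delta'}\delta\prec\delta'$, which settles the finite lines. For an infinite line, the relation $-s_{\delta_k}\delta_{k-1}=\delta_{k+1}$ gives $\delta_1\prec\delta_2\prec\cdots$, and likewise $\cdots\prec\delta_2'\prec\delta_1'$. Finally $s_{\delta_k}\delta'_l=\delta_{2k+l-1}\succ\delta_k$ gives $\delta_k\prec\delta_l'$. So $\prec$ restricts to the angular order on every line, and is a reflection order.
\end{proof}

\subsection{From biclosed sets to torsion classes}
We use Dyer's lifts of $W$ to the braid group, known as Mikado braids (see \cite{G}). For $B\in\Bic$ and any word $w=s_{i_1}\cdots s_{i_k}$, put
\[
\tw_{w,B}:=\tw_{i_1}^{\epsilon_1}\cdots\tw_{i_k}^{\epsilon_k},\qquad
\epsilon_r=\begin{cases}+1&\text{if }s_{i_1}\cdots s_{i_{r-1}}\alpha_{i_r}\in\widehat B,\\-1&\text{otherwise.}\end{cases}
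\]
This does not depend on the word. Indeed, a subword $s_is_i$ receives opposite signs, and commuting letters keep their signs. A subword $s_is_js_i$ with $(\alpha_i,\alpha_j)=-1$ receives signs $\epsilon,\epsilon',\epsilon''$ with $\epsilon'\in\{\epsilon,\epsilon''\}$, since $B$ is biclosed. For such signs $\tw_i^\epsilon\tw_j^{\epsilon'}\tw_i^{\epsilon''}=\tw_j^{\epsilon''}\tw_i^{\epsilon'}\tw_j^{\epsilon}$.

Therefore $\tw_{w,B}$ depends only on $w$ and $B\cap N(w)$, and
\begin{equation}\label{cocycle}
\tw_{ww',B}=\tw_{w,B}\,\tw_{w',\,w^{-1}\cdot B}.
\end{equation}

\begin{defi}
Put $E(w,j,B):=\tw_{w,B}S_j\in\D$. We call it a \emph{positive object} of $B$ if $w\alpha_j\in\widehat B$, and a \emph{negative object} of $B$ otherwise.
\end{defi}

The next proposition is the heart of the proof.

\begin{prop}\label{key}
Let $B\in\Bic$ and $\T\in\tors$.
\begin{itemize}
\item[(1)] If $B\subset\B(\T)$, then all positive objects of $B$ lie in $\U_\T$.
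\item[(2)] If $B\supset\B(\T)$, then all negative objects of $B$ lie in $\V_\T$.
\end{itemize}
\end{prop}
\begin{proof}
Put $B'=\B(\T)$. Assume first that $B=B'$. By the definition of $s_i\T$ and Proposition \ref{count}(2), we have $\tw_{w,B}^{-1}\U_\T=\U_{\T_1}$ for a torsion class $\T_1$ with $\B(\T_1)=w^{-1}\cdot B$. The module $S_j$ lies in $\T_1$ if $w\alpha_j\in\widehat B$, and in $\T_1^\perp$ otherwise. This proves both assertions in this case.

(1) We use induction on $\ell(w)$, for all biclosed $B\subset B'$ at once. Let $\nu=w\alpha_j\in\widehat B$. By Proposition \ref{chain}(1), choose a reflection order $\prec$ in which $B$ and $B'$ are initial. Let $A_0$ be the largest initial section between $B$ and $B'$ with $\nu\in\widehat{A_0}$. Then $\nu\in\widehat A$ for every section $A$ between $B$ and $A_0$.

We first show that $E(w,j,A_0)\in\U_\T$. This is known if $A_0=B'$. Otherwise $\nu$ is negative, $-\nu\in B'$ and $A_0=\{\alpha\mid\alpha\prec-\nu\}$. Then $\ell(ws_j)<\ell(w)$, and
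\[
E(w,j,A_0)=\tw_{ws_j,A_0}\tw_j^{-1}S_j=E(ws_j,j,A_0\cup\{-\nu\})[1].
\]
This is a shift by $[1]$ of a positive object, so it lies in $\U_\T$ by induction.

As $A$ decreases from $A_0$ to $B$, the object $E(w,j,A)$ changes only when one of the finitely many roots $\beta\in N(w)$ is removed. Put $A=\{\alpha\mid\alpha\prec\beta\}$ and $A'=A\cup\{\beta\}$. It suffices to show that $E(w,j,A')\in\U_\T$ implies $E(w,j,A)\in\U_\T$.

Split a reduced word as $w=ys_iz$ with $y\alpha_i=\beta$. By Lemma \ref{flip}, $(ys_i)^{-1}\cdot A'=y^{-1}\cdot A$. Put $M=E(z,j,y^{-1}\cdot A)$. The words for $w$ relative to $A'$ and $A$ have the same signs except at the letter $s_i$. So \eqref{cocycle} gives
\[
E(w,j,A')=\tw_{y,A}\tw_iM,\quad E(w,j,A)=\tw_{y,A}\tw_i^{-1}M,\quad E(yz,j,A)=\tw_{y,A}M .
\]
The third object is positive, because $yz\alpha_j=s_\beta\nu\in s_\beta\widehat{A'}=\widehat A$. Since $\ell(yz)<\ell(w)$, it lies in $\U_\T$ by induction. Lemma \ref{skein}(1), applied to $\tw_{y,A}^{-1}\U_\T$, now gives $E(w,j,A)\in\U_\T$.

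(2) The argument is dual. Start from the smallest section $A_0$ between $B'$ and $B$ with $\nu=w\alpha_j\notin\widehat{A_0}$. Either $A_0=B'$, or $\nu$ is negative and
\[
E(w,j,A_0)=E(ws_j,j,A_0\setminus\{-\nu\})[-1]\in\V_\T
\]
by induction. Then add the roots of $N(w)$ one at a time, using the same three objects and Lemma \ref{skein}(2).
\end{proof}

\begin{thm}\label{adj}
For every $B\in\Bic$ there are torsion classes $\T_B$ and $\T^B$ with $\B(\T_B)=B=\B(\T^B)$ such that, for all $\T\in\tors$,
\[
\T_B\subset\T\iff B\subset\B(\T),\qquad \T\subset\T^B\iff\B(\T)\subset B .
\]
\end{thm}
\begin{proof}
Let $\U(B)$ be the smallest subcategory which contains the positive objects of $B$ and is closed under extensions and $[1]$. For each $j$, either $S_j=E(1,j,B)$ or $S_j[1]=E(s_j,j,B)$ is a positive object. So $\D^{\le-1}\subset\U(B)$. Proposition \ref{key}(1) for $\T=\A$ gives $\U(B)\subset\D^{\le0}$. Hence $\U(B)=\U_{\T_B}$ for a torsion class $\T_B$.

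By \eqref{cocycle}, $\U(B)=\tw_{s_i,B}\,\U(s_i\cdot B)$. If $\alpha_i\in B$, then $S_i\in\T_B$. If $\alpha_i\notin B$, then $\tw_i\U(B)=\U(s_i\cdot B)\subset\D^{\le0}$ does not contain $\tw_iS_i=S_i[-1]$, so $S_i\notin\T_B$. Thus $\B(\T_B)$ and $B$ contain the same simple roots, and $s_i\T_B=\T_{s_i\cdot B}$.

These statements hold for all $B$, and every root is $W$-conjugate to a simple root. So Proposition \ref{count}(2) gives $\B(\T_B)=B$. The first equivalence now follows from Proposition \ref{key}(1).

Dually, the negative objects generate under extensions and $[-1]$ a subcategory between $\D^{\ge1}$ and $\D^{\ge0}$. It equals $\V_{\T^B}$ for a torsion class $\T^B$, and the same argument applies with Proposition \ref{key}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
(1) By Proposition \ref{count} and Theorem \ref{adj}, $\B$ is a surjection onto $\Bic$ with a left and a right adjoint. So it preserves all meets and joins. Joins in $\Bic$ are closures of unions by Proposition \ref{chain}(2).

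(2) Let $X$ be a real brick. Then $\T_{J(X)}\subset\TT(X)$. By Proposition \ref{count}(1), $\B(\TT(X)_*)=J(X)\setminus\{\dv X\}$, so $\T_{J(X)}\not\subset\TT(X)_*$. By (T2), $\T_{J(X)}=\TT(X)$. Hence
\begin{equation}\label{member}
X\in\T\iff J(X)\subset\B(\T).
\end{equation}
So $\B(\T)$ determines the real bricks in $\T$. The converse is clear.

(3) The real bricks in $\T_B$ generate a torsion class with image $B$, which must be $\T_B$ by minimality. By (2), it is the only torsion class generated by real bricks with image $B$. Thus $B\mapsto\T_B$ is an order-preserving inverse.
\end{proof}

\begin{exam}
Consider two vertices joined by two edges. The Kronecker modules with source $1$ form a full subcategory of $\A$. Their preinjective indecomposables are real bricks, with dimension vectors $(k,k-1)$. These vectors form a biclosed set $B$ which is neither finite nor cofinite, and the preinjectives generate $\T_B$. Adding any set of simple regular modules gives another torsion class with image $B$. So the fibres of $\B$ can be very large.
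\end{exam}

\section{Real bricks, semibricks and 2-term collections}

\subsection{Semibricks and canonical join representations}
\begin{proof}[Proof of Theorem \ref{main2}]
(1) If $B\subsetneq J(X)$, then $\T_B\subsetneq\TT(X)$, so $B\subset J(X)\setminus\{\dv X\}$ by (T2). Hence $J(X)$ is completely join-irreducible. It determines $\TT(X)=\T_{J(X)}$, and so it determines $X$. Every biclosed set $B$ is the join of the $J(X)$ with $X\in\T_B$ real, which gives surjectivity.

(2) If $\Hom_\Pi(X,Y)=0$, then $\B({}^\perp Y)$ contains $J(X)$ and $\B(\TT(Y)_*)=J(Y)\setminus\{\dv Y\}$. It does not contain $J(Y)$, by \eqref{member}.

Conversely, let $B$ be a biclosed set as in the statement. Then $\T^B$ contains $X$ and $\TT(Y)_*$, and hence all proper quotients of $Y$. A non-zero map $X\to Y$ would exhibit $Y$ as an extension of two objects of $\T^B$. This contradicts $\dv Y\notin B$.

(3) Let $\sS$ be a semibrick of real bricks and $B=\bigvee_{X\in\sS}J(X)$, so that $\T_B=\TT(\sS)$. No $X\in\sS$ can be omitted, since the join of the others lies in $\B({}^\perp X)$. If $B=\bigvee B_\lambda$, then $\T_B=\bigvee\T_{B_\lambda}$. For $X\in\sS$, some $\T_{B_\lambda}$ thus has a non-zero map to $X$. By (T2) it contains $X$, so $J(X)\subset B_\lambda$. Hence the representation is canonical.

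Conversely, let $C$ be a canonical join representation. Each member is a join of sets $J(X)$, and so equals one of them. Suppose that $J(X)\ne J(Y)$ are members and $\Hom_\Pi(X,Y)\ne0$. Then $Y\in\TT(X)\vee\TT(Y)_*$. So $J(Y)$ can be replaced by $J(Y)\setminus\{\dv Y\}$ without changing the join, a contradiction.

Finally, if $B$ is a finite join of sets $J(X)$, then $\T_B$ is generated by a finite semibrick by (T4). Each of its members labels a lower cover of $\T_B$. This cover changes $\B$, by the minimality of $\T_B$, so the label is real.
\end{proof}

\subsection{An explicit description}
We call $\beta\in\Phi^+$ a \emph{green root} of $B\in\Bic$ if $\beta\in B$ and $B\setminus\{\beta\}$ is biclosed. We call it a \emph{red root} if $\beta\notin B$ and $B\cup\{\beta\}$ is biclosed.

If $\beta$ is green, Theorem \ref{adj} shows that $\T_B\cap\T^{B\setminus\{\beta\}}\lessdot\T_B$. Dually, a red root gives an upper cover of $\T^B$. Now take any cover of torsion classes whose images are $B$ and the set obtained by toggling $\beta$, and any $w,j$ with $w\alpha_j=\beta$. Since $\beta\notin N(w)$, Lemma \ref{cover}(2) applies along a reduced word for $w$. It shows that the label is
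\[
X_{\beta,B}:=\tw_{w,B}S_j .
\]

\begin{thm}\label{list}
Write $\beta\in\Phi^+$ as $w\alpha_j$, where $w=s_{i_1}\cdots s_{i_k}$ and each reflection raises the height. Choose a finite $m$ with $N(w)\cup\{\beta\}\subset\Phi_m$. The real bricks of dimension vector $\beta$ are in bijection with the sets $A\cap N(w)$, where $\beta\notin A$ and both $A$ and $A\cup\{\beta\}$ are biclosed in $\Phi_m$. The brick is $\tw_{i_1}^{\epsilon_1}\cdots\tw_{i_k}^{\epsilon_k}S_j$, where $\epsilon_r=+1$ exactly when $s_{i_1}\cdots s_{i_{r-1}}\alpha_{i_r}\in A$.
\end{thm}
\begin{proof}
Every real brick labels a cover, so it has this form. Conversely, by Proposition \ref{chain}(1), every such $A$ is $B\cap\Phi_m$ for a biclosed set $B$ with red root $\beta$. So the displayed object is the real brick $X_{\beta,B}$.

It remains to recover the signs from the brick $X$. Since $(\beta,\alpha_{i_1})>0$, there is a non-zero map between $X$ and $S_{i_1}$ in at least one direction, by the Calabi--Yau property. Let $X$ label $\T\lessdot\T'$. If $\epsilon_1=+1$, then $S_{i_1}\in\T$ and $\Hom_\Pi(S_{i_1},X)=0$. If $\epsilon_1=-1$, then $S_{i_1}\notin\T'$ and $\Hom_\Pi(X,S_{i_1})=0$. So $X$ determines $\epsilon_1$, and we continue with $\tw_{i_1}^{-\epsilon_1}X$.
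\end{proof}

In type $A$, the $k$ signs play the role of the choices, above or below, made by an arc at its $k$ intermediate points. We close with the counterpart of double arc diagrams. Put
\[
\X(B):=\{X_{\beta,B}\mid\beta\text{ green}\}\sqcup\{X_{\beta,B}[1]\mid\beta\text{ red}\}.
\]

\begin{thm}\label{double}
Let $B\in\Bic$.
\begin{itemize}
\item[(1)] $\X(B)=\tw_{w,B}\,\X(w^{-1}\cdot B)$ for all $w\in W$.
\item[(2)] For distinct $X,Y\in\X(B)$, we have $\Hom_\D(X,Y[n])=0$ for all $n\le0$.
\item[(3)] For $w\in W$, the set $\X(N(w))$ is a 2-term simple-minded collection in $\D$.
\end{itemize}
\end{thm}
\begin{proof}
(1) By \eqref{cocycle} we may take $w=s_i$. For roots other than $\alpha_i$ use Lemma \ref{cover}(2). For $\alpha_i$ use $\tw_iS_i=S_i[-1]$.

(2) The classes of $X$ and $Y$ are linearly independent roots, so they have the same sign on some chamber of $W$. By (1), we may therefore assume that both come from green roots, or both from red roots. Up to a common shift they are then labels of two lower covers of $\T_B$, or of two upper covers of $\T^B$. The claim follows from (T3).

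(3) We have $w^{-1}\cdot N(w)=\emptyset$ and $\X(\emptyset)=\{S_i[1]\mid i\in I\}$. Now apply (1).
\end{proof}

Thus a semibrick $\sS$ of real bricks determines its red partners by root combinatorics: take the closure $B$ of $\bigcup_{X\in\sS}J(X)$, find the red roots of $B$, and apply the formula for $X_{\beta,B}$. This extends to every graph the passage from noncrossing to double arc diagrams in \cite{M2}.

\end{document}
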